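\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}

\begin{document}

\title[Metastability of a non-reversible Ising model]
{Metastability of a Non-reversible, Two-dimensional Ising Model at Fixed Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor Ising model on the torus of side $N\uparrow\infty$, at a fixed low temperature and without external field. It evolves under the sum of the heat-bath dynamics and K\"unsch's directed dynamics, so that the Gibbs measure is stationary but not reversible. We prove that the magnetization converges to a two-state Markov chain. For every positive strength of the drive the time scale is $N^{3/2}e^{2\tau N}$, where $\tau$ is the surface tension, while reversible dynamics need at least $N^{2}e^{2\tau N}$. Both estimates hold up to powers of $\log N$. Non-reversibility thus changes the order of the Eyring--Kramers prefactor. The new exponent is of Kardar--Parisi--Zhang type: we show that an interface of length $N$ has diffusion constant $N^{-1/2}$, again up to logarithms.
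\end{abstract}

\maketitle

\section{Introduction}

The Eyring--Kramers formula is by now known for several non-reversible dynamics which preserve a Gibbs measure. Landim and Seo proved it for random walks in a potential field \cite{LS1} and applied it to the mean-field Potts model \cite{LS2}. Lee and Seo \cite{LeS} treated diffusions, and Kim and Seo \cite{KS2} treated lattice Ising and Potts models in a fixed volume at vanishing temperature. In these results the drive affects only the constant in the formula. This is unavoidable when the generator is a sum of short cycles, as in \cite{LS2}, because a sector condition then makes the capacities comparable to the reversible ones \cite{GL}.

Mean-field models stand in for short-range systems at fixed temperature in a growing volume, about which much less is known. For the reversible Ising model in a square with free boundary, the exponential rate of the relaxation time was found in \cite{Ma, CGMS}. Relaxation within one phase is studied in \cite{LMST, GG}. On the torus of side $N$, the prefactor has been analyzed heuristically \cite{BBB}, and Kim and Seo \cite{KS1} obtained it when the inverse temperature satisfies $e^\beta\gg N^3$. We know of no published result which identifies its order at a fixed temperature.

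This article determines the order of the prefactor, at fixed temperature, for a non-reversible Ising dynamics. The drive is given by the rates of K\"unsch \cite{Ku}, in which a spin sees only its northern and eastern neighbors. They preserve the Gibbs measure, but they make interfaces drift \cite{GB, GoL}. We prove that an arbitrarily weak drive accelerates the transitions by a power of $N$.

The mechanism is the following. To pass from one phase to the other, the system forms a strip bounded by two interfaces which wind around the torus. Such configurations have probability of order $Ne^{-2\tau N}$. The two interfaces have the same velocity, so the width of the strip changes only through fluctuations. If an interface has diffusion constant $D$, the strip needs a time $N^2/D$ to fill the torus, and transitions are separated by a time $(N/D)\,e^{2\tau N}$. Without drive, $D$ is at most about $1/N$. With drive, we show that $D$ is about $N^{-1/2}$.

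This value of $D$ is the prediction of the Kardar--Parisi--Zhang (KPZ) theory. It was obtained for the totally asymmetric exclusion process by a matrix ansatz \cite{DEM}, and for the KPZ equation through the Cole--Hopf transformation \cite{DGK}. Neither tool is available here. From \cite{MP, DGK} we take the idea of locating an interface by lowering an independent copy onto it, and from \cite{DGK} the role of Brownian motion in a wedge of angle $2\pi/3$.

The main new step is to show that the event that two independent interfaces touch is conserved by the drive, up to local corrections at the contact points. The proof exchanges the two copies on a cluster, in the spirit of \cite{KM, CMR, Sh}. This gives the upper bound on $D$. It also gives the lower bound, because two touching interfaces are equivalent to one interface of length $2N$, whose velocity differs by the finite-size correction of Krug and Meakin \cite{KrM}.

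We do not remove the logarithms, and we do not treat temperatures close to the critical one or arbitrary initial configurations.

\section{Model and Results}

\subsection{Ising Model}

Let $\bb T_N=\bb Z_N^2$, and let $\mu$ be the probability measure on $\{-1,1\}^{\bb T_N}$ proportional to $\exp\{\beta\sum_{\{x,y\}}\sigma_x\sigma_y\}$, where the sum runs over nearest-neighbor edges. Write $M=\sum_x\sigma_x$. Denote by $\mu^\pm$ the pure phases on $\bb Z^2$, by $m_\beta=\mu^+[\sigma_0]$ the spontaneous magnetization, and by $\tau=2\beta+\log\tanh\beta$ the surface tension. Set
\[
z=e^{-2\beta},\qquad \sS=\sinh 2\beta,\qquad \sC=\cosh 2\beta .
\]

\subsection{Spin Dynamics}

Let $\sigma^x$ be $\sigma$ with the spin at $x$ reversed, and $\nabla_xf(\sigma)=f(\sigma^x)-f(\sigma)$. The heat-bath rates and the directed rates are
\[
c^0_x=\Big(1+\exp\Big\{2\beta\sigma_x\sum_{y\sim x}\sigma_y\Big\}\Big)^{-1},\qquad
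c^\pm_x=\exp\{-2\beta\sigma_x(\sigma_{x\pm e_1}+\sigma_{x\pm e_2})\}.
\]
Fix $\alpha,\kappa\ge0$ with $\alpha+\kappa>0$, and let $\sigma(t)$ be the Markov chain generated by
\[
\mc L=\sum_x\mc L_x,\qquad \mc L_x=c_x\nabla_x,\qquad c_x=\alpha c^0_x+\kappa c^+_x .
\]
The measure $\mu$ is stationary, see \eqref{ward} below. The adjoint $\mc L^*$ is obtained by replacing $c^+$ with $c^-$, that is, by the reflection $x\mapsto-x$.

\subsection{Metastability}

\begin{theorem}\label{main}
There exists $\beta_0$ such that the following holds for $\beta\ge\beta_0$ and all $\alpha,\kappa$ as above. There is a sequence $\theta_N$ such that, starting from $\mu(\,\cdot\,|M>0)$, the finite-dimensional distributions of $N^{-2}M(\sigma(\theta_Nt))$ converge to those of the Markov chain on $\{-m_\beta,m_\beta\}$ which starts from $m_\beta$ and jumps at rate one. Moreover, for some $C=C(\beta,\alpha,\kappa)$ and all large $N$:
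\begin{enumerate}
\item If $\kappa>0$, then
\[
(\log N)^{-C}\,N^{3/2}e^{2\tau N}\;\le\;\theta_N\;\le\;(\log N)^{C}\,N^{3/2}e^{2\tau N}.
\]
\item If $\kappa=0$, then $\theta_N\ge(\log N)^{-C}N^2e^{2\tau N}$. A lower bound of the same form holds for the inverse spectral gap of every spin-flip dynamics with bounded rates which is reversible for $\mu$.
\end{enumerate}
\end{theorem}

The proof rests on an estimate for a single interface. Let $H=2N^{12}$, and let $\nu$ be the Ising measure on $\bb Z_N\times\bb Z_H$, antiperiodic in the vertical direction. We view its configurations as functions on $\bb Z_N\times\bb Z$ with $\sigma_{x+He_2}=-\sigma_x$. The measure $\nu$ is also stationary.

A typical configuration, in the sense of Section \ref{sec3}, has one interface per period $2H$ with the plus phase below it. Let $h(i)$ be the height of the site just below the highest crossing of this interface with column $i$, and let $X=h(0)\in\bb Z_{2H}$. Define $\nabla_xX$ as the increment of $X$ of least modulus if $\sigma$ and $\sigma^x$ are typical, and as $0$ otherwise. Let $v=\nu[\sum_xc_x\nabla_xX]$. The \emph{displacement} $Y_t$ is the sum of the increments of $X$ up to time $t$, minus $vt$. Let $V(t)=\bb E_\nu[Y_t^2]$.

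\begin{theorem}\label{kpz}
Let $\beta\ge\beta_0$ and $\kappa>0$. For large $N$ and $N^{3/2}\le t\le N^3$,
\[
(\log N)^{-C}\,tN^{-1/2}\;\le\;V(t)\;\le\;(\log N)^C\,tN^{-1/2}.
\]
\end{theorem}

Throughout, $\beta$ is large and $\ell=\lceil(\log N)^2\rceil$. Constants denoted by $C_0$ are absolute, while $C$ and $c$ may depend on $\beta,\alpha,\kappa$. All may change from line to line. We write $a\lesssim b$ if $a\le(\log N)^Cb$ for large $N$, and $a\asymp b$ if $cb\le a\le Cb$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$, and $\epsilon_N$ denotes such a quantity. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

Section \ref{sec3} contains the equilibrium estimates. The conservation law for two replicas is proved in Section \ref{sec4}, Theorem \ref{kpz} in Section \ref{sec5}, and Theorem \ref{main} in Section \ref{sec6}.

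\section{Structure of Interfaces}\label{sec3}

\subsection{Partition Functions}

Add to the lattice the diagonals $\{x+e_1,x+e_2\}$, give each edge $e$ a coupling $J_e$, and write $\partial_e=\partial/\partial J_e$. All quantities and their derivatives are evaluated at $J_e=\beta$ on nearest-neighbor edges and $J_e=0$ on diagonals. Let
\[
\partial=\sS^2\sum_{e\text{ diagonal}}\partial_e-\sC\sS\sum_{e\text{ vertical}}\partial_e .
\]
Denote by $Z^p_n$ and $Z^a_n$ the partition functions on $\bb Z_n\times\bb Z_H$, respectively periodic and vertically antiperiodic. Define $\vartheta(p)>0$ by $\cosh\vartheta(p)=\sC^2/\sS-\cos p$. Its minimum is $\vartheta(0)=\tau$, and $\vartheta''(0)=1/\sinh\tau$. By Laplace's method,
\begin{equation}\label{vn}
\mf v_n:=-2\sS\,\frac{\int_{-\pi}^\pi\cos p\;e^{-n\vartheta(p)}dp}{\int_{-\pi}^\pi e^{-n\vartheta(p)}dp}
=-2\sS+\frac{\sS\sinh\tau}{n}+O(n^{-2}).
\end{equation}

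\begin{lemma}\label{exact}
For $n\in\{N,2N\}$,
\[
Z^a_n/Z^p_n\asymp Hn^{-1/2}e^{-\tau n},\qquad \partial\log(Z^a_n/Z^p_n)=-\mf v_n+\epsilon_N .
\]
Moreover, $\log[2Z^p_{2N}/(Z^p_N)^2]$ and its derivative by $\partial$ are negligible.
\end{lemma}

\begin{proof}
We use the exact solution on the triangular lattice \cite[(68), (69), (73)]{WH}. For horizontal, vertical and diagonal couplings $J_1,J_2,J_3$, let
\[
P(k_1,k_2)=\prod_j\cosh2J_j+\prod_j\sinh2J_j-\sum_j\sinh(2J_j)\cos k_j,\qquad k_3=k_1-k_2 .
\]
For $a,b\in\{0,1\}$, let $\Pi_{ab}$ be the product of $(4P)^{1/2}$ over $k_1\in\frac{2\pi}n(\bb Z_n+\frac a2)$ and $k_2\in\frac{2\pi}H(\bb Z_H+\frac b2)$. Below the critical temperature,
\[
2Z^p_n=\Pi_{11}+\Pi_{10}+\Pi_{01}+\Pi_{00},\qquad 2Z^a_n=\Pi_{11}+\Pi_{10}-\Pi_{01}-\Pi_{00}.
\]
Let $i\vartheta(p)$ be the zero of $P(\cdot,p)$ in the upper half-plane, which extends the definition of $\vartheta$ to nearby couplings. Then $P(k_1,p)=A(p)|1-e^{-\vartheta(p)-ik_1}|^2$ for some $A(p)>0$, so that
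\[
\log\Pi_{ab}=\sum_p\Big\{\frac n2\log4A(p)+\log\big|1-(-1)^ae^{-n\vartheta(p)}\big|\Big\}.
\]
The summand is periodic and analytic in a fixed strip. Hence the sum and its derivative may be replaced by integrals with an error $O(e^{-cH})$. This gives the last assertion. It also gives $Z^a_n/Z^p_n=\frac H{2\pi}\int e^{-n\vartheta}dp$, with a relative error which is negligible together with its derivative.

A direct computation yields
\[
\partial P=2\sS\,[P\cos k_2-\sin k_2\,(\partial_{k_1}P+\partial_{k_2}P)].
\]
Differentiating $P(i\vartheta(p),p)=0$, we get $\partial\vartheta=-2\sS\,(i+\vartheta')\sin p$. An integration by parts now gives $\partial\int e^{-n\vartheta}dp=2\sS\int\cos p\;e^{-n\vartheta}dp$.
\end{proof}

\subsection{Contours}

A \emph{contour} $\gamma$ is a connected component of the set of dual edges which separate opposite spins. It is \emph{short} if its number of edges $|\gamma|$ is less than $N$, and \emph{long} otherwise. Let $\bar\sigma$ be the configuration obtained by erasing the short contours. The sets $\{\bar\sigma=\pm1\}$ are the \emph{plus and minus phases} of $\sigma$. We use the following standard low-temperature facts \cite[Ch.~3]{DKS}, \cite[Ch.~5]{FV}.

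\begin{enumerate}
\item[(E1)] Given the long contours, prescribed short contours are all present with probability at most $\prod z^{|\gamma|}$. Hence $k$ prescribed edges all belong to short contours with probability at most $(C_0z)^k$.
\item[(E2)] After summing over the short contours and dividing by their partition function, a family $\gamma$ of long contours has weight $z^{|\gamma|}\exp\{-\sum_A\Phi(A)\}\le z^{|\gamma|}$. The sum runs over the connected sets $A$ of dual edges which touch $\gamma$. The coefficient $\Phi(A)$ depends only on the shape of $A$, and $|\Phi(A)|\le(C_0z)^{|A|}$.
\item[(E3)] Given the long contours, the short contours in two regions at distance at least $\ell$ are independent, up to a negligible error in total variation. With the same error, at distance at least $\ell$ from the long contours and from any boundary, their law is the one in the absence of these. In a box of side at most $N/2$ this is their law under $\mu^\pm$.
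\end{enumerate}

An \emph{interface} is a contour homologous, modulo $2$, to a horizontal circle. It is \emph{flat} if its vertical extent is at most $\ell\sqrt N$, and if the columns which it crosses exactly once divide it into parts with at most $\ell$ edges each. On $\bb T_N$ we also allow vertical interfaces. A configuration is \emph{typical} if its short contours have at most $\ell$ edges and its long contours are flat interfaces. In the antiperiodic system we require that there be exactly one interface, denoted by $\gamma$. By planar duality, typical configurations have the following property.

\begin{enumerate}
\item[(T)] A path of equal spins with diameter larger than $\ell$ lies in the phase of the same sign. Conversely, a band of $3\ell$ rows contained in one phase contains a winding cycle of spins of that sign.
\end{enumerate}

Consider three independent samples of $\nu$, with interfaces $\gamma^0,\gamma^1,\gamma^2$ and heights $h^0,h^1,h^2$. For a site $x$, let $\mc W_x$ be the event that the three interfaces are flat, that $|h^j(x_1)-x_2|\le\ell^3$ for $j=0,1,2$ and one lift of $x$, and that either $h^1,h^2\le h^0+\ell$ everywhere or $h^1,h^2\ge h^0-\ell$ everywhere.

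\begin{lemma}\label{walk}
Under $\nu$ the configuration is typical w.o.p., and the same is true on $\bb Z_{2N}\times\bb Z_H$. Let $U$ be a set of at most $2\ell$ dual edges whose horizontal projection lies in an interval $I$ of length $n\le\ell$. Then
\begin{equation}\label{loc}
\nu[U\subset\gamma]\le C\,C_0^n\,z^{0.9(|U|-n)}.
\end{equation}
If $x_1$ is within distance $\ell$ of $I$, then for $j=0,1$,
\begin{equation}\label{wedge}
\nu^{\otimes3}[\,U\subset\gamma^j,\ \mc W_x\,]\lesssim C_0^n\,z^{0.9(|U|-n)}\,H^{-3}N^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
By (E2), the straight interface has weight at least $(z/2)^N$, while all families of long contours with more than $1.01N$ edges have total weight at most $(C_0z)^{1.01N}$. We may therefore assume that there is a single long contour, with an error $e^{-cN}$.

\emph{Random walk representation.} We follow \cite[Ch.~4]{DKS}. Let $n(A,\gamma)$ be the number of edges of $\gamma$ which touch $A$. Then $\sum_A(C_0z)^{|A|}n(A,\gamma)=\iota|\gamma|+O(e^{-cN})$ for a small constant $\iota$. Adding and subtracting this sum in (E2), we write the weight of $\gamma$ as
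\[
(ze^{-\iota})^{|\gamma|}\prod_A\big(1+\phi(A,\gamma)\big),\qquad 0\le\phi(A,\gamma)\le(C_0z)^{|A|}.
\]
Expanding the product gives a positive measure on interfaces decorated with sets $A$. Cut a decorated interface at each column which is crossed by exactly one edge of $\gamma$ and by no decoration. The weight factorizes over the resulting \emph{pieces}.

The \emph{excess} of a piece is its number of edges, decorations included, minus its width. The width is at most one plus the excess, and there are at most $C_0^k$ pieces with excess $k$. Hence there is $\lambda\in[ze^{-\iota},2z]$ such that $\mathbf p=\lambda^{-\text{width}}\times\text{weight}$ is a probability on pieces, and $\mathbf p(\text{excess}=k)\le(C_0z)^k$. Interfaces with no cut have excess at least $N$ and contribute $e^{-cN}$.

The interface is thus a cyclic sequence of pieces with total increment $(N,0)$, weighted by $\prod\mathbf p$. The vertical increment is symmetric under $\mathbf p$. By the local limit theorem, the random walk with these steps visits $(k,y)$ with probability at most $Ck^{-1/2}$, and it visits $(k,0)$ with probability at least $ck^{-1/2}$. In particular the normalization has order $N^{-1/2}$. Typicality follows from exponential tail bounds for the walk and from (E1).

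Call \emph{central} the at most $n+2$ pieces whose projection meets $I$. If $U\subset\gamma$, their total excess is at least $|U|-n$. Let $\mc A$ be an event which depends on the $\lfloor N/10\rfloor$ pieces on each side of the central ones. Up to an error $e^{-cN}$, the remaining pieces have total width at least $N/4$, and the sum over them is at most $CN^{-1/2}$. Therefore
\begin{equation}\label{dom}
\nu[\text{central excess}=k,\ \mc A]\le C\,C_0^n\,2^{-k}z^{0.9k}\,\mathbf p^{\otimes}(\mc A)+e^{-cN},
\end{equation}
where the pieces are independent under $\mathbf p^\otimes$. This proves \eqref{loc}.

\emph{The wedge.} Each height $h^j(x_1)$ is uniform and independent of the shape of the interface, which gives a factor $C(\ell^3/H)^3$. Apply \eqref{dom} to the three interfaces. Central excesses larger than $\ell^2$ can be discarded because of the factor $2^{-k}$. It remains to show that, on each side of $x_1$, three independent walks satisfy the ordering in $\mc W_x$ over $\lfloor N/10\rfloor$ columns with probability $\lesssim N^{-3/4}$.

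By the strong approximation of \cite{KMT}, the sums of the vertical increments stay within $\ell$ of a Brownian motion w.o.p. The number of pieces in $i$ columns is within $\ell\sqrt i$ of its mean. Hence, w.o.p., the height at distance $i$ differs from a fixed multiple of a Brownian motion $B^j(i)$ by $O(\ell^3(1+i)^{1/4})$. Let $f(t)=2\ell^4(t\vee\ell^{20})^{1/4}$. By symmetry it suffices to bound the probability that
\[
B^0(t)+f(t)\ge B^1(t)\vee B^2(t),\qquad 0\le t\le N/11 .
\]
Since $\int f'^2\le\ell^{-2}$, the Cameron--Martin density which replaces $f(t)$ by $f(0)$ is at most $e$, outside an event whose contribution is negligible. The processes $B^0-B^1$ and $B^0-B^2$ have correlation $1/2$. After a linear change of variables, the event says that a planar Brownian motion stays in a wedge of angle $2\pi/3$. Starting at distance $\rho$ from the apex, it does so up to time $t$ with probability at most $C(\rho^2/t)^{3/4}$ \cite{Sp}. Here $\rho\le Cf(0)\lesssim1$.
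\end{proof}

\subsection{Strips}

A \emph{strip} is a configuration on $\bb T_N$ whose long contours are two parallel interfaces at distance at least $N/20$. Denote by $\mc S$ the set of strips.

\begin{lemma}\label{strip}
We have $\mu(\mc S)\asymp Ne^{-2\tau N}$, also if $N/20$ is replaced by $N/40$. Under $\mu(\,\cdot\,|\mc S)$ the configuration is typical w.o.p., and each pair of positions at distance at least $N/10$ has probability $\asymp N^{-2}$. Outside a set of measure $\epsilon_N\mu(\mc S)$, every configuration with $|M|\le2$ is a strip whose interfaces are at distance at least $N/4$.
\end{lemma}

\begin{proof}
By (E2), the weight of two distant interfaces factorizes up to a factor $1+\epsilon_N$. By Lemmata \ref{exact} and \ref{walk}, the interfaces with a given position have total weight $\asymp N^{-1/2}e^{-\tau N}$, and all but a negligible fraction of this weight comes from flat ones. This gives the first two assertions.

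For the last one, note that $e^{-2\tau N}\ge e^{-4\beta N}$. By (E2) we may assume that the long contours have at most $2.01N$ edges in total. By (E1),
\[
\mu\Big[\exp\Big\{\frac{3\beta}{2N}\sum_{\gamma\text{ short}}|\gamma|^2\Big\}\Big]
\le\exp\Big\{\frac{3\beta N}2\sum_{k\ge4}k^2C_0^ke^{-\beta k/2}\Big\}\le e^N .
\]
A short contour surrounds at most $|\gamma|^2/16$ sites. Thus, outside a set of measure $e^{N-4.8\beta N}$, the configurations $\sigma$ and $\bar\sigma$ differ at no more than $N^2/5$ sites. If $|M|\le2$, each phase then has at least $0.29N^2$ sites.

Let $n_1$ and $n_2$ be the numbers of rows and columns on which $\bar\sigma$ is not constant, so that $n_1+n_2\le1.005N$. If both were less than $N$, all constant rows and columns would have the same sign, and one phase would have at most $n_1n_2<0.26N^2$ sites. Hence, say, $n_2=N$ and $n_1\le0.005N$. There are then at least $0.28N$ constant rows of each sign. They form exactly two cyclic runs, since otherwise every column would be crossed four times. Each of the two gaps between the runs contains an interface, and no length is left for a third long contour.
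\end{proof}

\section{A Conservation Law for Two Replicas}\label{sec4}

In this section and the next we work in the antiperiodic system, and $Z=Z^a_N$. Let $w(\sigma)=\exp\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y$, and define
\[
\delta_x^\pm=\sS^2\,\partial_{\{x\pm e_1,x\pm e_2\}}-\sC\sS\,\big(\partial_{\{x,x\pm e_1\}}+\partial_{\{x,x\pm e_2\}}\big),\qquad \delta_x=\delta^-_x-\delta^+_x .
\]
Expanding the exponential in $c_x^\pm$ gives $\delta^\pm_xw=(c^\pm_x-\sC^2)w$. Moreover, $w(\sigma^x)c^+_x(\sigma^x)=w(\sigma)c^-_x(\sigma)$. Hence, for every function $\psi$,
\begin{equation}\label{ward}
\sum_{\sigma_x}\psi\,\delta_xw=\sum_{\sigma_x}w\,c^+_x\nabla_x\psi,\qquad\text{and}\qquad\sum_x\delta_x=0 .
\end{equation}
The second identity holds because each edge appears once with each sign. Together they show that the Gibbs measure is stationary.

\smallskip\noindent\textbf{Bonds.}
For two configurations $\sigma,\sigma'$, let $s=(\sigma+\sigma')/2$ and $d=(\sigma-\sigma')/2$. Primes refer to the second configuration. Declare each edge open or closed by a variable $\omega_e\in\{1,0\}$, and give $\xi=(\sigma,\sigma',\omega)$ the weight
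\[
W(\xi)=\prod_{e=\{x,y\}}e^{2J_es_xs_y}\Big[e^{-2J_e|d_xd_y|}\one\{\omega_e=0\}+2\sinh(2J_e)\,\one\{\omega_e=1,\ d_xd_y=1\}\Big].
\]
The sum over $\omega_e$ of the factor of $e$ is $\exp\{J_e(\sigma_x\sigma_y+\sigma'_x\sigma'_y)\}$. Let $\mathbf P=W/Z^2$, with expectation $\mathbf E$. Under $\mathbf P$, the spins are independent samples of $\nu$. Given the spins, each nearest-neighbor edge with $d_xd_y=1$ is closed independently with probability $z^2$, and all other edges are closed. The weight depends on the signs of $d$ only through the constraint that they agree along open edges.

An \emph{odd cycle} is a cycle of open edges with odd horizontal winding number. Let
\[
K(\xi)=\one\{\text{there is no odd cycle}\}.
\]
This is our definition of the event that the two interfaces touch.

A dual edge is \emph{weak} if it belongs to a short contour of $\sigma$ or $\sigma'$, or if it crosses a closed edge with $d_xd_y=1$. Every edge on the boundary of an open cluster in $\{d\ne0\}$ is weak or belongs to a long contour. We call $\xi$ \emph{typical} if $\sigma$ and $\sigma'$ are typical and there is no self-avoiding dual path with $2\ell$ edges of either of the following kinds:
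\begin{enumerate}
\item[(i)] all its edges are weak;
\item[(ii)] its horizontal extent is at most $\ell$, and its edges which are not weak all belong to $\gamma$ or all belong to $\gamma'$.
\end{enumerate}
Given the interfaces, $k$ prescribed edges are weak with probability at most $(C_0z)^k$. Together with \eqref{loc}, this bounds the probability for a given path by $C\,C_0^\ell z^{0.9\ell}$. Thus $\xi$ is typical w.o.p.

\smallskip\noindent\textbf{Blocks.}
Let $E_x$ be the set of the six edges which appear in $\delta_x$. The \emph{exterior} of $x$ consists of the spins off $x$ and the bonds off $E_x$. We only consider exteriors whose diagonals are closed, since $W$ and $\delta_xW$ vanish otherwise. The site $x$ is \emph{pivotal} if the exterior has no odd cycle, but acquires one when the four edges at $x$ are added.

In that case some exterior cluster $\mc C_0$ contains a path which, together with $x$, forms a simple winding cycle $\pi$. Choose $\mc C_0$ and $\pi$ by a rule which depends only on the exterior bonds. The \emph{side clusters} are the other exterior clusters in $\{d\neq0\}$ which contain a neighbor of $x$.

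The \emph{block} of $\xi$ at $x$ is the set of configurations obtained by changing the spins at $x$ and the bonds in $E_x$ and, if $x$ is pivotal, by reversing $d$ on some side clusters. For each $x$ the blocks form a partition. A block $\mc B$ has boundedly many elements, their positive weights are comparable, and $|\delta_xW|\le CW(\mc B)$ on $\mc B$. A block is \emph{typical} if all its elements of positive weight are typical. The other blocks have negligible total probability.

The \emph{representative} of a pivotal $\xi$ is obtained by giving $d_x$ the sign of $\mc C_0$ and closing the edges of $E_x$.

\begin{lemma}\label{geom}
\textup{(1)} If $\xi$ is typical and $|X-X'|>3\ell\sqrt N$, then there is an odd cycle between the two interfaces and no site is pivotal.

\textup{(2)} Suppose that the block of $\xi$ at $x$ is typical and pivotal, and that $d=1$ on the lift of $\mc C_0$ near height $X$. In the representative, $h'\le h+\ell$ everywhere, and $x$ is within distance $2\ell+1$ of both interfaces. The outer boundary of a side cluster has at most $2\ell$ edges, and those which are not weak all belong to $\gamma$ or all belong to $\gamma'$. If $d=-1$ on $\mc C_0$, the same holds with $h$ and $h'$ exchanged.
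\end{lemma}

\begin{proof}
(1) Between the interfaces there is a band of $\ell\sqrt N/2$ rows on which $\bar\sigma=-\bar\sigma'$ is constant. By (i) and duality, it contains two distant winding cycles which cross no weak edge. Both configurations are constant along these cycles. By (T) we have $d\ne0$ there, so the cycles are open.

(2) By (1), the two interfaces lie in a thin band. By (T), every open path of diameter larger than $\ell$ lies in this band, so we may work on the cylinder. On $\pi$ we have $\sigma=1$ and $\sigma'=-1$, hence $\bar\sigma=1$ and $\bar\sigma'=-1$. As $\pi$ meets every column, $h'\le h+\ell$. No contour crosses $\pi$, so $\gamma$ lies above $\pi$ and $\gamma'$ lies below it.

The cluster $\mc C_0$ has no winding cycle, so it lifts to a finite connected subset of the plane. Its outer boundary is a simple dual circuit, which crosses the infinite lift of $\pi$ exactly at the two ends of $\pi\setminus\{x\}$. The circuit therefore consists of an upper and a lower arc, each of which starts next to $x$ and has more than $2\ell$ edges. The edges of the upper arc are weak or belong to $\gamma$. By (i), one of the first $2\ell$ belongs to $\gamma$. The lower arc gives the same conclusion for $\gamma'$.

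A side cluster and its outer boundary lie on one side of $\pi$, so this boundary meets at most one interface. If it had more than $2\ell$ edges, the $\ell$ edges on either side of a leftmost vertex of its lift would form a path of kind (ii).
\end{proof}

The next lemma is the conservation law.

\begin{lemma}\label{cons}
For every typical block $\mc B$ at $x$, $\sum_{\mc B}\delta_xW=\sum_{\mc B}K\,\delta_xW=0$.
\end{lemma}

\begin{proof}
Fix the spins at the four neighbors of $x$. The product of the factors of $W$ over $E_x$, summed over these bonds and over $\sigma_x,\sigma'_x$, is annihilated by $\delta_x$. This follows from \eqref{ward} with $\psi=1$, applied to each replica. It proves the first identity, and also the second one if $x$ is not pivotal, since $K$ is then constant on $\mc B$.

Let $x$ be pivotal, and let $G$ be the union of $\{x\}$, $\mc C_0$ and the side clusters. If we also allow the sign of $\mc C_0$ to vary, the sum is doubled, because reversing $d$ on all of $G$ preserves $W$ and $K$.

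Fix a vertical dual line far from $x$. Call an assignment of signs to $d$ on $G$ \emph{twisted} if the signs are opposite along the open edges which cross this line, and equal along the other open edges. Now fix $s_x$ and the bonds in $E_x$. No cycle in $G$ winds vertically, since $G$ lies in a thin band. If $K=0$, there is no twisted assignment. If $K=1$, there are two for each connected component, which is also the number of ordinary assignments.

We may therefore drop the factor $K$ and sum over twisted assignments instead. In this new sum, fix the signs on the exterior clusters. No edge of $E_x$ crosses the line, so the remaining sum vanishes by the first paragraph.
\end{proof}

We also need a signed version of $1-K$. Let $K^+=1$ if $\sigma,\sigma'$ are typical, $|X-X'|\le0.4H$, and there is an odd cycle on which $d=1$, the sign being read within distance $H/2$ of height $X$. Let $K^+=0$ otherwise.

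Consider a typical block on which $|X-X'|\le0.4H$. If it is pivotal, every odd cycle meets $\mc C_0$, because the side clusters are small. Thus $K^+\equiv1-K$ or $K^+\equiv0$ on the block. If it is not pivotal, $K^+$ is constant on it. Indeed, odd cycles of opposite signs cannot coexist, as they force opposite orders of $\gamma$ and $\gamma'$, and a cycle through a diagonal can be rerouted through $x$ in another element of the block. Hence Lemma \ref{cons} also holds for $K^+$ on such blocks.

\smallskip\noindent\textbf{The cost of a pivotal site.}
For a rectangle $R$, let $q_{x,R}(\sigma)$ be the conditional probability, given $\sigma$, that the block at $x$ is typical and pivotal and, unless $R=\{x\}$, that $R$ is the smallest rectangle containing some side cluster.

\begin{lemma}\label{piv}
If $R$ has $m$ rows and $n$ columns, then $\nu[q_{x,R}^2]\lesssim z^{2(m\wedge n)}H^{-3}N^{-3/2}$.
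\end{lemma}

\begin{proof}
Treat the two signs of $\mc C_0$ separately. The event depends only on the exterior of $x$, so its conditional probability does not depend on $\sigma_x$. At the cost of a constant factor we may therefore require $\xi$ to be its own representative.

The second moment is then the probability that the event occurs for two conditionally independent copies of $(\sigma',\omega)$. By Lemma \ref{geom}, $\mc W_x$ occurs. If $R\neq\{x\}$, there is in addition a dual circuit around a neighbor of $x$, with horizontal extent $n$ and with $k$ edges, $2(m+n)\le k\le2\ell$. Its edges are weak for the first copy, except for a subset $U$ of one interface. Condition on the three interfaces, pay $(C_0z)^{k-|U|}$ for the weak edges, and apply \eqref{wedge}. Summing over circuits and subsets, we obtain $H^{-3}N^{-3/2}$ times at most
\[
\sum_{k\ge2(m+n)}C_0^k\,z^{0.9(k-n)}\le z^{0.7(2m+n)}\le z^{2(m\wedge n)},
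\]
up to a power of $\log N$.
\end{proof}

\begin{proposition}\label{key}
Let $\psi$ be a function of $\sigma$ with $|\psi|\le H$. Suppose that either
\begin{enumerate}
\item[(a)] $\chi=K$ and $\varphi=\psi$, or
\item[(b)] $\chi=K^+$, $\varphi=\psi\,\one\{|X'|\le H/4\}$, and $\psi$ vanishes off $\{|X|\le H/8\}$.
\end{enumerate}
Then, for every $x$,
\[
\Big|\mathbf E\big[\chi\,(\mc L_x+\mc L'_x)\varphi\big]-\frac\kappa{Z^2}\sum_\xi\chi\varphi\,\delta_xW\Big|
\lesssim\frac1{H^{3/2}N^{3/4}}\Big(\sum_{|y-x|\le2\ell}\nu[(\nabla_y\psi)^2]\Big)^{1/2}+\epsilon_N .
\]
\end{proposition}

\begin{proof}
Decompose both terms over the blocks at $x$. Atypical blocks contribute $\epsilon_N$, and blocks on which $\varphi$ vanishes contribute nothing. On any other block which is not pivotal, $\chi$ is constant. The two terms then cancel, by \eqref{ward} and the reversibility of $c^0$.

On a typical pivotal block $\mc B$ we have $\varphi=\psi$, by Lemma \ref{geom}(1). By Lemma \ref{cons}, neither term changes if a constant is subtracted from $\psi$. Both are therefore bounded by $C\,\mathbf P(\mc B)$ times the oscillation of $\psi$ on $\mc B$.

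Let $\nu_R$ be the conditional expectation given the spins off $R$. If $\sigma$ and $\tilde\sigma$ agree off $R$, then $|\psi(\sigma)-\psi(\tilde\sigma)|\le|\psi-\nu_R\psi|(\sigma)+|\psi-\nu_R\psi|(\tilde\sigma)$. Any two values of $\sigma$ in $\mc B$ are joined by at most four moves, each of which reverses the spin at $x$ or the spins of one side cluster. The pivotal blocks thus contribute at most
\[
C\sum_R\nu\big[q_{x,R}\,|\psi-\nu_R\psi|\big].
\]
The canonical path bound \cite{Ma} states that, in an $m\times n$ rectangle with arbitrary boundary conditions,
\[
\nu_R[(\psi-\nu_R\psi)^2]\le C\,mn\,e^{4\beta(m\wedge n)}\sum_{y\in R}\nu_R[(\nabla_y\psi)^2].
\]
Since $e^{4\beta}=z^{-2}$ and there are at most $C\ell^4$ rectangles, the Schwarz inequality and Lemma \ref{piv} complete the proof.
\end{proof}

\section{Motion of an Interface}\label{sec5}

\subsection{Velocities}

Let $X_x\in[-H/2,H/2)$ be $X-x_2$ modulo $H$ if $\sigma$ is typical, and $0$ otherwise. Between typical configurations, a flip at $y$ modifies the interface only within distance $\ell+1$ of $y$. Hence $\sum_y|\nabla_yX|\le C\ell^3$. Moreover, w.o.p., $\nabla_yX_x=\nabla_yX$ whenever $|y-x|\le2\ell$.

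The next lemma says that two touching interfaces move like one interface of length $2N$.

\begin{lemma}\label{vel}
We have $v=\kappa\mf v_N+\epsilon_N$, $\mathbf E[K]\asymp\sqrt N/H$, and
\[
\frac1{Z^2}\sum_x\sum_\xi KX_x\,\delta_xW=\mf v_{2N}\,\mathbf E[K]+\epsilon_N .
\]
\end{lemma}

\begin{proof}
Let $Z_K=\sum_\xi KW$. A configuration on $\bb Z_{2N}\times\bb Z_H$ is a pair $(\sigma,\sigma')$ on $N$ columns whose roles are exchanged across a vertical line. Thus $Z^a_{2N}$ is the sum of $W$ over twisted signs of $d$. By the counting in Lemma \ref{cons}, it differs from $Z_K$ only by terms with a vertically winding open cycle. By (T), such a cycle is impossible when the configuration on $2N$ columns is typical, even if one diagonal is open. Hence $\log(Z_K/Z^a_{2N})$ and its derivative by $\partial$ are negligible. Lemma \ref{exact} gives the order of $\mathbf E[K]=Z_K/Z^2$.

Let $D_y$ be the part of $\partial$ carried by the edges between rows $y$ and $y+1$. The sum of $\delta_x$ over row $y$ is $D_{y-1}-D_y$. With $x_2\in(-H/2,H/2]$, it follows that $\sum_xx_2\delta_x=\partial-HD_{H/2}$. By vertical translation invariance,
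\[
\sum_x\sum_\xi KX_x\,\delta_xW=-2H\,(\partial-HD_{H/2})\sum_\xi KW\one\{X=0\}.
\]
The term with $\partial$ equals $-\partial Z_K$, up to $\epsilon_NZ^2$.

By Lemma \ref{geom}(1) and (T), on typical configurations $K\one\{X=0\}$ vanishes unless both interfaces lie in the band $|x_2|\le N$, and it is then determined by $\xi$ in this band. After summing over the bonds near row $H/2$, the derivative $D_{H/2}$ inserts the factor $D_{H/2}\log w$ for each replica. By (E3), each such factor may be replaced by its mean in the periodic system, which is $H^{-1}\partial\log Z^p_N$. The right-hand side is therefore
\[
-Z_K\,\partial\log\big[Z_K/(Z^p_N)^2\big]+\epsilon_NZ^2=\mf v_{2N}Z_K+\epsilon_NZ^2,
\]
by Lemma \ref{exact}. The same computation for one replica gives $Z^{-1}\sum_x\sum_\sigma X_x\delta_xw=\mf v_N+\epsilon_N$. In view of \eqref{ward}, and since the reversible rates do not contribute to $v$, this is the first assertion.
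\end{proof}

\subsection{Fluctuations}

Let $\mc D(f)=\frac12\sum_x\nu[c_x(\nabla_xf)^2]$ be the Dirichlet form, which is the same for $\mc L^*$. For a function $g$, the expressions $\mc L(X+g)$ and $\mc D(X+g)$ are defined through the increments $\nabla_xX+\nabla_xg$.

The function $g_t(\sigma)=\bb E_\sigma[Y_t]$ is invariant under vertical translations, $|g_t|\le C\ell^3t$, and $\frac d{dt}g_t=\mc L(X+g_t)-v$. As $Y_r+g_{t-r}(\sigma(r))$, $0\le r\le t$, is a martingale,
\begin{equation}\label{V}
V(t)=\nu[g_t^2]+2\int_0^t\mc D(X+g_r)\,dr .
\end{equation}
Theorem \ref{kpz} follows from the next two propositions.

\begin{proposition}\label{low}
If $\kappa>0$ and $N^{3/2}\le t\le N^3$, then $tN^{-1/2}\lesssim V(t)$.
\end{proposition}

\begin{proof}
Let $Q=2H\,\mathbf E[K|\sigma]$. By Lemmata \ref{vel} and \ref{geom}(1), $\nu[Q]\asymp\sqrt N$ and $\nu[Q^2]\lesssim N$. Apply Proposition \ref{key}(a) at $x$ with $\psi=X_x+g_r$, multiply by $2H$, and sum over the $NH$ sites. The terms $\sum_\xi Kg_r\delta_xW$ add up to zero, because $\sum_x\delta_x=0$. By Lemma \ref{vel} and the Schwarz inequality,
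\[
\Big|\frac d{dr}\nu[Qg_r]+\kappa(\mf v_N-\mf v_{2N})\,\nu[Q]\Big|\lesssim N^{-1/4}\,\mc D(X+g_r)^{1/2}+\epsilon_N .
\]
By \eqref{vn}, the second term on the left is $\asymp N^{-1/2}$. Integrating over $[0,t]$ and using \eqref{V}, we get
\[
tN^{-1/2}\lesssim\big(N^{1/2}+N^{-1/4}t^{1/2}\big)\,V(t)^{1/2}.
\]
For $t\ge N^{3/2}$ the second term in the parentheses dominates.
\end{proof}

\begin{proposition}\label{up}
For $t\le N^3$, $V(t)\lesssim N+tN^{-1/2}$. If $\kappa=0$, then $V(t)\lesssim N+t/N$.
\end{proposition}

\begin{proof}
Define the translation invariant function
\[
g=2H\,\mathbf E\big[(K^+-\one\{X'\le X\})\,\one\{|X-X'|\le3\ell\sqrt N\}\,\big|\,\sigma\big],
\]
with $g=0$ on atypical configurations. Since $X'$ is uniform, $|g|\lesssim\sqrt N$. Let $\psi'=\one\{|X'|\le H/4\}$. By Lemma \ref{geom}(1), on $\{|X|\le H/7\}$,
\begin{equation}\label{F}
2H\,\mathbf E[K^+\psi'|\sigma]=X+g+\text{constant},
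\end{equation}
up to an error negligible in $L^2(\nu)$. A flip at $x$ changes the conditional expectation by at most $q_{x,\{x\}}$, up to a similar error. By Lemma \ref{piv} and translation invariance,
\begin{equation}\label{DF}
\mc D(X+g)\lesssim H^2\cdot NH\cdot H^{-3}N^{-3/2}=N^{-1/2}.
\end{equation}

Let $u$ be invariant under vertical translations, with $|u|\le N^4$, and let $\psi=u\,\one\{|X|\le H/8\}$. Then $\mc D(\psi)\le2\mc D(u)+N^{-3}$, by the choice of $H$. Sum Proposition \ref{key}(b) over $x$ and multiply by $2H$. The terms with $\delta_x$ cancel. By \eqref{F}, the terms with $\mc L_x$ give $\nu[\psi\,\mc L^*(X+g)]+\epsilon_N$.

In the terms with $\mc L'_x$, only positions $X'$ near $\pm H/4$ contribute. There $K^+=0$ near $H/4$ and $K^+=1$ near $-H/4$. The mean upward flux of $X'$ across a given level is $v/2H$, so these terms give $v\,\nu[\psi]+\epsilon_N$. Since $X$ is uniform and independent of translation invariant functions, we conclude that
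\begin{equation}\label{drift}
\big|\nu\big[u\,\{\mc L^*(X+g)+v\}\big]\big|\lesssim N^{-1/4}\mc D(u)^{1/2}+N^{-1}.
\end{equation}

The adjoint process has velocity $-v$ and, by time reversal, the same function $V$. Let $g^*_t$ be the analogue of $g_t$ for this process, and $u_t=g^*_t-g$. Then $\frac d{dt}u_t=\mc L^*u_t+\mc L^*(X+g)+v$. By \eqref{drift},
\[
\frac d{dt}\nu[u_t^2]\le-\mc D(u_t)+(\log N)^CN^{-1/2}.
\]
Hence $\nu[u_t^2]+\int_0^t\mc D(u_r)\,dr\lesssim N+tN^{-1/2}$. Together with \eqref{V} and \eqref{DF}, this proves the first bound.

If $\kappa=0$, choose instead $g$ so that $X+g=N^{-1}\sum_ih(i)$. Only the flips within distance $\ell+1$ of the interface change this average, each by at most $C\ell^2/N$. Thus $\mc D(X+g)\lesssim1/N$. By reversibility, the left-hand side of \eqref{drift} is at most $\{\mc D(X+g)\mc D(u)\}^{1/2}$, and we conclude in the same way.
\end{proof}

\section{Tunneling on the Torus}\label{sec6}

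\subsection{Comparison of Interfaces}

Attach to each site two Poisson processes of \emph{up} and \emph{down} marks, with rate $\bar c=\max c_x$. Each mark carries a uniform variable in $[0,\bar c]$. An up mark reverses a minus spin, and a down mark reverses a plus spin, if this variable is at most the current rate. The rates are attractive, so this construction preserves the order of configurations. The configuration at time $t$ is increasing in the set of up marks and decreasing in the set of down marks.

Let $t_0=N^{1/10}$, $r=N^{1/5}$ and $b=N^{2/3}$, and let $B(x,r)$ be the box of radius $r$ around $x$. By finite speed of propagation, w.o.p. and for all initial configurations, $\sigma_x(t_0)$ is unchanged if the marks off $B(x,r)$ are deleted. We first show that within a phase this spin is a function of the marks alone.

\begin{lemma}\label{coal}
There are translation covariant functions $\Psi^\pm_x$ of the marks in $B(x,r)\times[0,t_0]$ such that, for the dynamics on $\bb Z^2$ started from $\mu^\pm$, $\sigma_x(t_0)=\Psi^\pm_x$ w.o.p.
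\end{lemma}

\begin{proof}
The measure $(\mu^++\mu^-)/2$ is stationary, as a limit of the measures $\mu$. The dynamics preserves spatial ergodicity and is continuous in time, so $\mu^+$ is stationary.

By \cite[Corollary 2]{LMST}, the heat-bath dynamics in a square of side $n=2^k-1$ with plus boundary conditions has mixing time at most $n^{C\log n}$. Take $n\asymp\ell$. By monotonicity and (E3), the heat-bath processes on $\bb Z^2$ started from all pluses and from $\mu^+$ agree w.o.p. at a given site at time $t_1=t_0^{1/2}$.

Let $f_t=e^{t\mc L}\sigma_0$ for $t\le t_0$. Since $\sum_x\|\nabla_xf_t\|_\infty\le C(1+t)^2$, the image of $f_t$ under the heat-bath semigroup at time $t_1$ has negligible variance under $\mu^+$. The Dirichlet form decreases along a reversible semigroup, so $\operatorname{Var}(f_t)\le Ct_1\mc D(f_t)+\epsilon_N$, where $\mc D$ now refers to $\mu^+$. As $\frac d{dt}\operatorname{Var}(f_t)=-2\mc D(f_t)$, it follows that $\operatorname{Var}(f_{t_0})$ is negligible.

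Let $G$ be an increasing function with values $\pm1$ of the spins in a finite set $B$. Then $\operatorname{Var}(G)\le\sum_{x\in B}\operatorname{Cov}(G,\sigma_x)$, a simple case of the inequality of \cite{DRT}. Indeed, reveal the spins one at a time, with filtration $\mc F_k$. The $k$-th martingale increment of $G$ is $a_k(\sigma_k-\mu^+[\sigma_k|\mc F_{k-1}])$, with $0\le a_k\le1$ by the FKG inequality. Its second moment is at most $\mu^+[\operatorname{Cov}(G,\sigma_k|\mc F_{k-1})]$, which is at most $\operatorname{Cov}(G,\sigma_k)$, again by FKG.

Apply this, for fixed marks in $B(0,r)$, to the spin $G$ at the origin at time $t_0$. Averaging over the marks bounds the mean of $\operatorname{Var}(G)$ by $Cr^2\operatorname{Var}(f_{t_0})^{1/2}+\epsilon_N$. Let $\Psi^+_0$ be the more likely value of $G$, and define $\Psi^-_0$ by symmetry.
\end{proof}

A typical configuration is \emph{regular} if, starting from it, the following holds with probability at least $1-\epsilon_N$:
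\begin{equation}\label{reg}
\begin{gathered}
\Psi^-_x\le\sigma_x(t_0)\le\Psi^+_x\quad\text{for all }x,\\
\sigma_x(t_0)=\Psi^\pm_x\quad\text{if }B(x,2r)\text{ lies in the }\pm\text{ phase of }\sigma(0).
\end{gathered}
\end{equation}
For a suitable negligible sequence $\epsilon_N$, configurations are regular w.o.p. under each of $\mu$, $\nu$ and $\mu(\,\cdot\,|\mc S)$. By Markov's inequality it suffices to check \eqref{reg} on average. The equalities follow from (E3) and Lemma \ref{coal}.

For the inequalities, condition on the spins off $B(x,2r)$. The law in $B(x,r+1)$ then lies stochastically between the laws with minus and with plus boundary conditions, and these are within $\epsilon_N$ of $\mu^-$ and $\mu^+$. This settles the cases of $\mu$ and $\nu$. For strips, note also that the configurations which agree off $B(x,2r)$ with a typical strip have measure at most $C\mu(\mc S)$, by Lemma \ref{strip}.

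The stationary process visits a given set before time $N^3$ with probability at most a polynomial in $N$ times the measure of the set. Call a regular configuration \emph{good} if the process started from it avoids w.o.p., up to time $N^3$, the configurations which are not regular. On $\bb T_N$ we only require that it avoid the strips which are not regular. By Markov's inequality again, configurations are good w.o.p. under $\nu$ and under $\mu(\,\cdot\,|\mc S)$.

For an interface of a strip, the displacement is again the change of its position minus $vt$. By spin reversal and by the symmetry $x_1\leftrightarrow x_2$, it suffices to consider horizontal interfaces with the plus phase below.

\begin{lemma}\label{comp}
Start from a good antiperiodic configuration, or from a good strip whose interfaces are at distance at least $N/8$. The displacement $Y$ of each interface can be coupled with two copies $Y^\pm$ of the stationary antiperiodic displacement so that, w.o.p.,
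\[
Y^-_t-2b\le Y_t\le Y^+_t+2b,\qquad t\le N^3 .
\]
For a strip this holds until one of the six displacements exceeds $N/100$ in modulus, and until then the configuration is a regular strip.
\end{lemma}

\begin{proof}
Consider a strip. A flip in a typical strip whose interfaces are more than $N/15$ apart produces a strip. Up to the stated time, the process is therefore a regular strip w.o.p.

Let $X_0$ be the initial position of the interface. Start two antiperiodic processes $\sigma^\pm$ from samples of $\nu$, translated to the positions $X_0\pm b$. Let them use the marks of $\sigma$ in the window $|x_2-X_0-vt|\le N/25$, and independent marks elsewhere. The windows of the two interfaces are disjoint. We claim that, at the times $kt_0$ with $k\ge1$,
\[
\sigma\le\sigma^+\quad\text{on the band }|x_2-X_0-vt|\le N/30 .
\]
Let $k=1$. For each $x$ in the band, either $B(x,2r)$ lies in the plus phase of $\sigma^+(0)$, or it lies in the minus phase of $\sigma(0)$. In both cases \eqref{reg} gives the inequality. Suppose now that the claim holds at time $kt_0$. If $B(x,r+1)$ lies in the band at that time, the inequality at $x$ is preserved by monotonicity. Otherwise $x$ is near the edge of the band, far from all interfaces, and the two spins equal the same $\Psi^\pm_x$ at time $(k+1)t_0$.

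By (T), the claim implies that the interface of $\sigma$ is at most $3\ell\sqrt N$ above that of $\sigma^+$. Between these times the displacements vary by at most $\ell^4t_0$ w.o.p. This proves the upper bound, and the lower bound is symmetric. For an antiperiodic initial configuration, use a window of half-width $H/10$, which w.o.p. is not left before time $N^3$.
\end{proof}

\begin{lemma}\label{mom}
Fix $\eta>0$ and let $a=\eta N$. Suppose that $T\le N^3$ and that $V(t)\le a^2$ for $t\le T$. Then $\bb E_\nu[\sup_{t\le T}Y_t^4]\le C_0a^4$ for large $N$. If also $V(T)=a^2$, then $\bb P_\nu[\pm Y_T\ge c_0a]\ge c_0$ for an absolute constant $c_0\in(0,1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{comp} and Chebyshev's inequality, $\bb P_\sigma[|Y_t|>10a]\le1/4$ for good $\sigma$ and $t\le T$. The stationary process stays good up to time $T$ w.o.p. Apply the strong Markov property when $|Y|$ first exceeds $20a$, and compare with $\bb P_\nu[|Y_T|>10a]\le1/100$. This gives $\bb P_\nu[\sup_{t\le T}|Y_t|>20a]\le1/50$.

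By Lemma \ref{comp} again, $\bb P_\sigma[\sup_{t\le T}|Y_t|>21a]\le1/2$ for good $\sigma$. Iterating, $\bb P_\nu[\sup_{t\le T}|Y_t|>22ja]\le2^{-j}+\epsilon_N$. The eighth moment of the supremum is polynomial in $N$, so the first assertion follows. Since $\bb E_\nu[Y_T]=0$, the second one follows from the H\"older and Paley--Zygmund inequalities.
\end{proof}

Say that a strip \emph{survives} if the conclusions of Lemma \ref{comp} hold up to time $T$, with all displacements at most $N/100$ in modulus. By the two lemmata, a good strip whose interfaces are at distance at least $N/8$ fails to survive with probability at most $C_0\eta^4+\epsilon_N$. Fix $\eta\le1/100$ so that this is at most $c_0^2/16$ for large $N$.

If $\kappa>0$, let $T$ be the first time at which $V(T)=a^2$. By Propositions \ref{low} and \ref{up},
\begin{equation}\label{T}
N^{5/2}\lesssim T\lesssim N^{5/2}.
\end{equation}
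If $\kappa=0$, let $T=N^3(\log N)^{-C}$, with $C$ so large that $V\le a^2$ on $[0,T]$.

\begin{lemma}\label{die}
Let $\kappa>0$. There is $T'\in[T,CT]$ with the following property. Starting from a regular strip whose plus phase lies in $0.6N$ consecutive rows, $\sigma(T')\le\Psi^-$ with probability at least $c$. Here $\Psi^-$ is built from the marks in $[T'-t_0,T']$.
\end{lemma}

\begin{proof}
Measure heights in a frame which moves with velocity $v$ and is initially centered on these rows. Let $l_k=0.3N+b-kc_0a/4$, and let $k_*\le C$ be the first index with $l_k<0$. Let $\Psi^{(k)}$ be equal to $\Psi^+$ on the rows $|x_2|\le l_k$ and to $\Psi^-$ elsewhere, both built from the marks in $[kT,kT+t_0]$.

At each time $kT$ with $k<k_*$, start two auxiliary processes, driven by the same marks as $\sigma$, from fixed good strips. Their plus phases have the end positions
\[
[-l_k-N/7,\ l_k+b]\qquad\text{and}\qquad[-l_k-b,\ l_k+N/7].
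\]
Such strips exist by Lemma \ref{strip}. Let $\mc A_k$ be the event that both survive and that, at time $(k+1)T$, the upper interface of the first is below $l_k-c_0a/3$ and the lower interface of the second is above $-l_k+c_0a/3$.

We claim that $\bb P[\mc A_k]\ge c_0^2/8$. Let $A_1$ be the event that, at time $(k+1)T$, the first process has a winding cycle of minus spins within distance $b$ of height $l_k-c_0a/2$. Define $A_2$ in the same way for the second process, at the opposite height. By (T) and Lemmata \ref{comp} and \ref{mom}, $\bb P[A_i]\ge c_0/2$. Both events are decreasing in the up marks and increasing in the down marks. The Harris--FKG inequality for Poisson processes gives $\bb P[A_1\cap A_2]\ge c_0^2/4$. If in addition both strips survive, then $\mc A_k$ holds by (T). This proves the claim.

The events $\mc A_k$ depend on disjoint time intervals, so they all hold with probability at least $(c_0^2/8)^{k_*}$. On this event, up to a negligible set, we show by induction that $\sigma(kT+t_0)\le\Psi^{(k)}$. For $k=0$ this is \eqref{reg}. By \eqref{reg}, both auxiliary processes of step $k$ dominate $\Psi^{(k)}$ at time $kT+t_0$, so they dominate $\sigma$ from then on. At time $(k+1)T$ they are regular, and each box $B(x,2r)$ with $|x_2|>l_{k+1}$ lies in the minus phase of one of them. By \eqref{reg}, their minimum is at most $\Psi^{(k+1)}$ a time $t_0$ later. Finally, take $T'=k_*T+t_0$.
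\end{proof}

\subsection{Metastability Result}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mc E^\pm$ be the set of regular configurations with $\bar\sigma\equiv\pm1$. Then $\mu(\mc E^\pm)=1/2-\epsilon_N$. By (E3), $M/N^2\to\pm m_\beta$ in probability under $\mu(\,\cdot\,|\mc E^\pm)$.

Starting from any point of $\mc E^\pm$, $\sigma(t_0)=\Psi^\pm$ w.o.p. The stationary process stays in $\mc E^+\cup\mc E^-$ up to time $t_0$ w.o.p., and no flip leads from one of these sets to the other. Hence the law of $\Psi^\pm$ is within $\epsilon_N$ of $\mu(\,\cdot\,|\mc E^\pm)$.

Let $u_t=e^{t\mc L}\operatorname{sgn}M$, which is increasing and odd, and let $\varrho(t)=\mu[u_0u_t]$. By the previous paragraph, $u_t$ is almost constant on each of $\mc E^\pm$ for $t\ge t_0$. Thus, uniformly in $t,t'\ge t_0$,
\begin{equation}\label{mult}
u_t=\pm\varrho(t)+o(1)\ \text{ on }\mc E^\pm,\qquad\varrho(t+t')=\varrho(t)\varrho(t')+o(1).
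\end{equation}
Let $\theta_N$ be the first time at which $\varrho=e^{-2}$.

\smallskip\noindent\textbf{Lower bound on $\theta_N$.}
Suppose that the stationary process visits $\{|M|\le2\}$ during $[0,T]$. By Lemma \ref{strip}, outside an event of probability $\epsilon_N\mu(\mc S)$, it does so at a good strip whose interfaces are at distance at least $N/4$. This strip survives with probability at least $1/2$, and then $\sigma(T)\in\mc S$. The visit has therefore probability at most $3\mu(\mc S)$. The sign of $M$ cannot change without such a visit, so $1-e^{-2}\le6(1+\theta_N/T)\mu(\mc S)$. Hence
\begin{equation}\label{lb}
\theta_N\ge c\,T/\mu(\mc S).
\end{equation}

\smallskip\noindent\textbf{Upper bound on $\theta_N$.}
Let $\kappa>0$ and $t_0\le t\le\theta_N-2T'$. For the stationary process indexed by $\bb R$,
\begin{equation}\label{dec}
\mu[u_t^2]-\mu[u_{t+2T'}^2]=\bb E\Big[\big\{u_t(\sigma(T'))-u_{t+2T'}(\sigma(-T'))\big\}^2\Big].
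\end{equation}
Suppose that $\sigma(0)$ is a strip which is regular for both $\mc L$ and $\mc L^*$, and that each of its phases lies in $0.6N$ consecutive rows. This has probability at least $c\mu(\mc S)$. Given $\sigma(0)$, the past and the future are independent.

By Lemma \ref{die} with the spins reversed, $\sigma(T')\ge\Psi^+$ with probability at least $c$. Since $\Psi^+\in\mc E^+$ w.o.p. and $u_t$ is increasing, \eqref{mult} then gives $u_t(\sigma(T'))\ge e^{-2}-o(1)$. By Lemma \ref{die} for the adjoint process, $u_{t+2T'}(\sigma(-T'))\le-e^{-2}+o(1)$ with probability at least $c$. Thus \eqref{dec} is at least $c\mu(\mc S)$. Summing over $t=t_0+2jT'$ and using $|u_t|\le1$, we get
\begin{equation}\label{ub}
\theta_N\le C\,T/\mu(\mc S).
\end{equation}

Since $\mu(\mc S)\asymp Ne^{-2\tau N}$, assertion (1) follows from \eqref{T}, \eqref{lb} and \eqref{ub}. If $\kappa=0$, \eqref{lb} gives the bound on $\theta_N$ in (2). In this case $\varrho(t)\le e^{-\lambda_Nt}$, where $\lambda_N$ is the spectral gap, so $\lambda_N\le2/\theta_N$. The Dirichlet form of any reversible spin-flip dynamics with bounded rates is at most a constant times the heat-bath one. This completes the proof of (2).

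\smallskip\noindent\textbf{Convergence.}
By \eqref{mult}, $\varrho(\theta_N/n)^n\to e^{-2}$ for each $n$, and $\varrho>0$ on $[0,\theta_N]$. Hence $\varrho(\theta_Nt)\to e^{-2t}$ for rational $t>0$. On this time scale, \eqref{mult} also shows that $\varrho$ is nonnegative and nonincreasing up to $o(1)$. The limit therefore holds for all $t>0$.

The initial law has a bounded density with respect to $\mu$, so at each given time the process lies in $\mc E^+\cup\mc E^-$ w.o.p. By \eqref{mult}, from any point of $\mc E^\pm$ the mean sign of $M$ after a time $\theta_Nt$ tends to $\pm e^{-2t}$. This is its value for the two-state chain with rate one. The Markov property yields the convergence of the finite-dimensional distributions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBB} K. Brendel, G. T. Barkema, H. van Beijeren: Magnetization reversal times in the two-dimensional Ising model. Phys. Rev. E {\bf 67}, 026119 (2003)

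\bibitem{CGMS} F. Cesi, G. Guadagni, F. Martinelli, R. H. Schonmann: On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. J. Stat. Phys. {\bf 85}, 55--102 (1996)

\bibitem{CMR} L. Chayes, J. Machta, O. Redner: Graphical representations for Ising systems in external fields. J. Stat. Phys. {\bf 93}, 17--32 (1998)

\bibitem{DEM} B. Derrida, M. R. Evans, D. Mukamel: Exact diffusion constant for one-dimensional asymmetric exclusion models. J. Phys. A {\bf 26}, 4911--4918 (1993)

\bibitem{DKS} R. Dobrushin, R. Koteck\'y, S. Shlosman: {\sl Wulff construction: a global shape from local interaction}. American Mathematical Society, 1992

\bibitem{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion: Sharp phase transition for random-cluster and Potts models via decision trees. Ann. of Math. {\bf 189}, 75--99 (2019)

\bibitem{DGK} A. Dunlap, Y. Gu, T. Komorowski: Fluctuation exponents of the KPZ equation on a large torus. Comm. Pure Appl. Math. {\bf 76} (2023). arXiv:2111.03650

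\bibitem{FV} S. Friedli, Y. Velenik: {\sl Statistical mechanics of lattice systems}. Cambridge University Press, 2017

\bibitem{GG} S. Ganguly, R. Gheissari: Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180 (2026)

\bibitem{GL} A. Gaudilli\`ere, C. Landim: A Dirichlet principle for non reversible Markov chains and some recurrence theorems. Probab. Theory Related Fields {\bf 158}, 55--89 (2014)

\bibitem{GB} C. Godr\`eche, A. J. Bray: Nonequilibrium stationary states and phase transitions in directed Ising models. J. Stat. Mech. (2009). arXiv:0911.4011

\bibitem{GoL} C. Godr\`eche, J.-M. Luck: Generic phase coexistence in the totally asymmetric kinetic Ising model. J. Stat. Mech. (2017). arXiv:1704.06120

\bibitem{KM} S. Karlin, J. McGregor: Coincidence probabilities. Pacific J. Math. {\bf 9}, 1141--1164 (1959)

\bibitem{KS1} S. Kim, I. Seo: Metastability of Ising and Potts models without external fields in large volumes at low temperatures. Commun. Math. Phys. {\bf 396} (2022). arXiv:2109.13583

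\bibitem{KS2} S. Kim, I. Seo: Approximation method to metastability: an application to nonreversible, two-dimensional Ising and Potts models without external fields. Ann. Probab. {\bf 53} (2025)

\bibitem{KMT} J. Koml\'os, P. Major, G. Tusn\'ady: An approximation of partial sums of independent RV's, and the sample DF. II. Z. Wahrsch. Verw. Gebiete {\bf 34}, 33--58 (1976)

\bibitem{KrM} J. Krug, P. Meakin: Universal finite-size effects in the rate of growth processes. J. Phys. A {\bf 23}, L987--L994 (1990)

\bibitem{Ku} H. K\"unsch: Non reversible stationary measures for infinite interacting particle systems. Z. Wahrsch. Verw. Gebiete {\bf 66}, 407--424 (1984)

\bibitem{LS1} C. Landim, I. Seo: Metastability of nonreversible random walks in a potential field and the Eyring--Kramers transition rate formula. Comm. Pure Appl. Math. {\bf 71}, 203--266 (2018)

\bibitem{LS2} C. Landim, I. Seo: Metastability of non-reversible, mean-field Potts model with three spins. J. Stat. Phys. {\bf 165}, 693--726 (2016)

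\bibitem{LeS} J. Lee, I. Seo: Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula. Probab. Theory Related Fields {\bf 182}, 849--903 (2022)

\bibitem{LMST} E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli: Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality. J. Eur. Math. Soc. {\bf 15}, 339--386 (2013)

\bibitem{MP} K. Mallick, S. Prolhac: Brownian bridges for late time asymptotics of KPZ fluctuations in finite volume. J. Stat. Phys. {\bf 173} (2018). arXiv:1805.03187

\bibitem{Ma} F. Martinelli: On the two-dimensional dynamical Ising model in the phase coexistence region. J. Stat. Phys. {\bf 76}, 1179--1246 (1994)

\bibitem{Sh} S. Sheffield: {\sl Random surfaces}. Ast\'erisque {\bf 304}, 2005

\bibitem{Sp} F. Spitzer: Some theorems concerning 2-dimensional Brownian motion. Trans. Amer. Math. Soc. {\bf 87}, 187--197 (1958)

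\bibitem{WH} M.-C. Wu, C.-K. Hu: Exact partition functions of the Ising model on $M\times N$ planar lattices with periodic--aperiodic boundary conditions. J. Phys. A {\bf 35}, 5189--5206 (2002)

\end{thebibliography}

\end{document}
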